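\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\DeclareMathOperator{\betti}{b_1}
\DeclareMathOperator{\ninj}{NInj}
\DeclareMathOperator{\lk}{Lk}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\free}{\mathbb{F}}
\newcommand{\zee}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\term}[1]{\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Adjoining roots and Krull dimension]{Adjoining roots to limit groups:\\
the optimal bound, and estimates for Krull dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that in a staircase of limit groups, built by adjoining
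  roots to a group with first Betti number $b\geq2$, at most $b-2$ of
  the epimorphisms have a kernel. This is optimal, and improves a
  theorem of Louder. By the same method we show that a sequence of
  proper epimorphisms of $n$--generated limit groups has length at
  most $n^{6n^2}$. We also construct such sequences of length
  $3\cdot2^{n-2}$.
\end{abstract}

\maketitle

\section{Introduction, Definitions, Results}

Adjoin roots to a limit group, and map the result onto another limit
group in such a way that the original group still embeds.
Louder~\cite{L4} proved that, along suitable towers of such moves, only
boundedly many of the maps have a kernel. This was the last step in his
proof that varieties over free groups have finite Krull dimension. Here
we find the best bound, and then estimate the Krull dimension itself.
We begin with notation.

A \term{limit group} is a finitely generated fully residually free
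group. We use the following standard facts freely; see
\cite{Sela,KM,BF,CG}. Limit groups are torsion free and have finite
classifying spaces, and their abelian subgroups are finitely generated.
They are CSA: maximal abelian subgroups are malnormal. In particular
the centralizer $Z_G(g)$ of a nontrivial element is abelian, and two
conjugate elements which commute are equal. A noncyclic limit group
maps onto $\zee^2$. We write $\betti$ for the first Betti number. The
\term{complexity} of a group $G$ with a finite classifying space is
\[
  c(G)=-\chi(G).
\]

\begin{definition}[Flight; staircase]
  A group $H$ is obtained from a subgroup $G$ by \term{adjoining roots}
  if it is generated by elements which have a positive power in $G$. A
  \term{flight} is a triple $(G,H,G')$ of limit groups, with $H$
  obtained from $G$ by adjoining roots, together with an epimorphism
  $H\onto G'$ which is injective on $G$.

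  A \term{staircase} $(\G,\HH)$ is a finite or infinite sequence of
  flights $(\G(i-1),\HH(i),\G(i))$, $i\geq1$. We write $\ninj(\G,\HH)$
  for the number of maps $\HH(i)\onto\G(i)$ with nontrivial kernel.
\end{definition}

The terminology is Louder's. His theorem \cite[Theorem~1.4]{L4} bounds
$\ninj$ by an unspecified function of three quantities: the first Betti
number, the depth of the analysis lattices of the groups $\HH(i)$, and
the number of conjugacy classes of centralizers to which roots are
adjoined. It also requires that the centralizers used at each step be
finite index extensions of those used at the step before. We need no
such hypothesis.

\begin{theorem}
  \label{thm:roots}
  In every flight $(G,H,G')$ we have $c(G')\leq c(G)$, and if equality
  holds then $H\onto G'$ is an isomorphism. Every staircase satisfies
  \[
    \ninj(\G,\HH)\leq\max\{0,\betti(\G(0))-2\}.
  \]
  For each value of $\betti(\G(0))\geq2$ the bound is attained by a
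  staircase of free groups in which one takes repeated square roots of
  a single element.
\end{theorem}

\begin{remark}
  A complexity with the property in the first sentence is asked for in
  \cite[Remark~1.5]{L4}, where its existence is doubted. The extremal
  staircases satisfy the hypotheses of \cite{L4}, so the bound is
  optimal in that setting too. If, as there, the Betti number is
  measured at $\G(1)$, the optimal bound reads
  $\max\{0,\betti(\G(1))-1\}$.
\end{remark}

Chains of irreducible varieties over a free group correspond to
sequences of proper epimorphisms of limit groups. Answering a question
of Sela, Louder showed that the length of such a sequence is bounded in
terms of the rank of the first group \cite[Theorem~1.1]{L}. We know of
no explicit bound in the literature, except for sequences of
\emph{strict} epimorphisms, which have length at most $3n$ in rank $n$
\cite{L1}. It turns out that no polynomial bound holds in general, but
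that the logarithm of the length has one.

\begin{theorem}
  \label{thm:krull}
  Let $n\geq2$, and let $L_0\onto L_1\onto\dotsb\onto L_k$ be a
  sequence of proper epimorphisms of limit groups with
  $\betti(L_0)\leq n$. Then
  \[
    k\leq n^{6n^2}.
  \]
  There is such a sequence with $L_0=\free_n$ and $k=3\cdot2^{n-2}$.
\end{theorem}

We have not closed the gap between these two estimates. The proofs use
neither Louder's theorems nor JSJ decompositions.

Both theorems rest on Lemma~\ref{lem:main}, which detects the kernel of
a map from a graph of groups in first $L^2$--homology. For free vertex
groups and a free target, its consequence Lemma~\ref{lem:euler} is
close to the results of Louder \cite{L3} and to the stronger dependence
theorem of Louder and Wilton \cite{LW}. The idea of proving that a map
is injective by sending the abelianization of its kernel to a vector
space over a division ring is taken from Jaikin-Zapirain \cite{JQ}, who
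applies it to adjunctions of roots in free pro-$p$ groups. Injectivity
on first $L^2$--homology is the $L^2$--independence of Antol\'in and
Jaikin-Zapirain \cite{AJ}.

\section{Splittings and complexity}

\subsection{Separated decompositions}

\begin{definition}[Separated]
  A \term{separated decomposition} of a group is a finite bipartite
  graph of groups decomposition, with \term{black} and \term{white}
  vertices, such that
  \begin{itemize}
  \item black vertex groups are limit groups, and white vertex groups
    are finitely generated free abelian;
  \item if $e\neq e'$ are edges of the Bass--Serre tree with the same
    black endpoint, then no nontrivial element fixing $e$ commutes with
    a nontrivial element fixing $e'$.
  \end{itemize}
\end{definition}

By CSA, the second condition holds if the nontrivial edge groups at
each black vertex are pairwise nonconjugate maximal abelian subgroups
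of its vertex group. A free splitting with limit vertex groups becomes
separated when each edge is subdivided by a trivial white vertex. A
finitely generated subgroup inherits a separated decomposition from its
minimal subtree; the vertex groups are finitely generated because the
edge groups are.

A nontrivial element cannot fix two edges at a black vertex. Its fixed
set therefore has diameter at most two and contains at most one white
vertex. This has three consequences:
\begin{itemize}
\item the centralizer of a hyperbolic element acts freely on the axis,
  and so is cyclic;
\item finitely generated noncyclic abelian subgroups are elliptic;
\item a white vertex group is the centralizer of each of its nontrivial
  elements.
\end{itemize}

If $Z$ is a maximal abelian subgroup of a limit group $\Gamma$, then
$\Gamma*_Z(Z\times\zee^k)$ is a limit group, and this decomposition is
separated. By Kharlampovich and Myasnikov \cite{KM}, see also
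\cite{CG}, every limit group embeds in the last term of a sequence
\begin{equation}
  \label{eq:ice}
  \Gamma_0<\Gamma_1<\dotsb<\Gamma_r,\qquad
  \Gamma_i=\Gamma_{i-1}*_{Z_i}(Z_i\times\zee^{k_i}),
\end{equation}
where $\Gamma_0$ is free of finite rank, $k_i\geq1$, and $Z_i$ is
maximal abelian in $\Gamma_{i-1}$.

\emph{We always take the $Z_i$ to be cyclic.} To arrange this, let
$Z_i$ be the first one which is not. It is conjugate to
$Y=Z_l\times\zee^{k_l}$ for some $l<i$, so we may omit step $i$ and add
$k_i$ to $k_l$. For $l<j<i$ the group $Z_j$ stays maximal abelian: its
generator is not conjugate into $Y$ in $\Gamma_{j-1}$, and so fixes
only one vertex of the tree of $\Gamma_{j-1}*_Y(Y\times\zee^{k_i})$.

\subsection{Hierarchies}

The proof of Theorem~\ref{thm:krull} passes through groups which need
not be limit groups.

\begin{definition}[Hierarchy]
  A \term{hierarchy} for a group $M$ is a finite rooted tree of
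  subgroups, called \term{nodes}, with root $M$. Each leaf is finitely
  generated free abelian, possibly trivial. Each other node is given as
  $A*_CB$ or $A*_C$, where the vertex groups are its children and $C$
  is trivial or infinite cyclic. The \term{size} of the hierarchy is
  twice the number of splittings plus the sum of the ranks of the
  leaves. A homomorphism from $M$ is \term{nondegenerate} if every
  nontrivial leaf and every nontrivial edge group has nontrivial image.
\end{definition}

A group with a hierarchy has a finite classifying space. Every limit
group has a hierarchy: embed it in $\Gamma_r$, cut the edges of the
induced decomposition one at a time, and induct on $r$.

If $D$ is a division ring, a homomorphism $M\to D^\times$ makes $D$ a
right $M$--module, and the groups $H_i(M;D)$ are left $D$--vector
spaces.

\begin{lemma}
  \label{lem:hierarchy}
  Let $M$ be a group with a hierarchy.
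  \begin{enumerate}
  \item $c(M)\leq\betti(M)-1$.
  \item If $M\to D^\times$ is nontrivial and nondegenerate, then
    $H_i(M;D)=0$ for $i\neq1$ and $\dim H_1(M;D)=c(M)$. Moreover
    $H_1(P;D)\to H_1(M;D)$ is injective for every node $P$.
  \item If $M\to D^\times$ is injective, then $H_2(N;D)=0$ for every
    subgroup $N$ of $M$.
  \item If $M$ has a nondegenerate homomorphism to a limit group, then
    $M$ is locally indicable.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) This holds for leaves. At a splitting put $\epsilon=1$ if $C$ is
  trivial and $\epsilon=0$ if not. The value of $c$ at the node exceeds
  the sum of its values at the children by exactly $\epsilon$, and the
  value of $\betti-1$ does so by at least $\epsilon$.

  (2) Let $z$ be an element of an abelian group $Z$ with nontrivial
  image in $D^\times$. Then $z-1$ acts invertibly on $D$ and as zero on
  $H_*(Z;D)$, so $H_*(Z;D)=0$. Thus leaves and edge groups have no
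  homology in positive degrees. The Mayer--Vietoris sequences give the
  injectivity, and the vanishing for $i\geq2$. Since the action is
  nontrivial $H_0(M;D)=0$, and so $\dim H_1(M;D)=-\chi(M)$.

  (3) Now no abelian subgroup has homology in positive degrees. Apply
  the Mayer--Vietoris sequence to the action of $N$ on the tree of the
  top splitting, and induct on the hierarchy.

  (4) The kernel meets all conjugates of edge groups trivially, so by
  induction it is a free product of free abelian groups. Limit groups
  are locally indicable, and local indicability is preserved by free
  products and extensions.
\end{proof}

\subsection{Division rings}

Let $Q$ be a countable locally indicable group. Let $\D(Q)$ be the
division closure of $\Q Q$ in the algebra $\mathcal U(Q)$ of operators
affiliated to the group von Neumann algebra $\mathcal N(Q)$. We need
three facts.
\begin{itemize}
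\item[(D1)] $\D(Q)$ is a division ring.
\item[(D2)] If $A<Q$, then $\D(A)\subset\D(Q)$, and the sum
  $\sum g\D(A)$, taken over representatives of the cosets $gA$, is
  direct.
\item[(D3)] If $A$ is a limit group, $J$ is a finitely presented left
  $\Q A$--module, and $\Q A\to E$ is a homomorphism to a division ring,
  then
  \[
    \dim\D(A)\otimes_{\Q A}J\leq\dim E\otimes_{\Q A}J.
  \]
\end{itemize}
The first is the strong Atiyah conjecture for locally indicable groups,
proved by Jaikin-Zapirain and L\'opez-\'Alvarez
\cite[Theorem~1.1]{JL}. The second is standard. Indeed $\mathcal U(A)$
is an Ore localization of $\mathcal N(A)$ \cite[Chapter~8]{Luck}, so
one may clear denominators on the right, and the subspaces
$g\,\ell^2(A)$ of $\ell^2(Q)$ are orthogonal. In particular $\D(Q)$ is
the Hughes-free division ring of $\Q Q$. The third says that $\D(A)$ is
the universal division ring of fractions of $\Q A$. Jaikin-Zapirain
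proves this for all residually (locally indicable and amenable) groups
\cite[Corollary~1.3]{JU}, and limit groups are residually torsion-free
nilpotent.

The next two lemmas are proved in Section~\ref{sec:cycles}, using only
what has been said so far. A \term{cocycle} is a map satisfying
$\delta(ab)=\delta(a)+a\delta(b)$.

\begin{lemma}
  \label{lem:cocycle}
  Let $x$ and $y$ be noncommuting elements of a limit group $A$. Then
  $c(A)\geq1$, and there is a cocycle $\delta\colon A\to\D(A)$ with
  $\delta(x)=0$ and $\delta(y)=1$.
\end{lemma}

\begin{lemma}
  \label{lem:main}
  Let $P$ have a separated decomposition, let $Q$ be a locally
  indicable group with a hierarchy, and let $\pi\colon P\to Q$ be
  injective on the vertex groups of $P$. If
  \[
    H_1(P;\D(Q))\to H_1(Q;\D(Q))
  \]
  is injective, then so is $\pi$.
\end{lemma}

\begin{lemma}
  \label{lem:euler}
  Let $P$ have a separated decomposition, and let $\pi\colon P\onto Q$
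  be an epimorphism to a nontrivial limit group which is injective on
  vertex groups. Then $c(Q)\leq c(P)$, with equality only if $\pi$ is
  an isomorphism.
\end{lemma}

\begin{proof}
  Take coefficients in $\D(Q)$. By Lemma~\ref{lem:hierarchy}, the
  vertex groups have no homology above degree one and the edge groups
  have none above degree zero. By Mayer--Vietoris the homology of $P$
  is concentrated in degree one, where its dimension is $c(P)$. An
  epimorphism induces a surjection on $H_1$, and $H_1(Q;\D(Q))$ has
  dimension $c(Q)$. Now apply Lemma~\ref{lem:main}.
\end{proof}

\section{Proof of Theorem~\ref{thm:roots}}

\subsection{The upper bound}

Let $(G,H,G')$ be a flight. If $G$ is trivial then so are $H$ and $G'$,
so suppose it is not. The group $H$ is generated by $G$ and finitely
many roots of nontrivial elements of $G$. After conjugating the roots
by elements of $G$, we can find pairwise nonconjugate maximal abelian
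subgroups $Z_1,\dotsc,Z_m$ of $G$ such that each root has a nontrivial
power in some $Z_i$. Let $Y_i<H$ be generated by $Z_i$ and the
corresponding roots. Since centralizers in $H$ are abelian, $Y_i$ is
free abelian and contains $Z_i$ with finite index. Since $Z_i$ embeds
in $G'$, so does $Y_i$.

Let $P$ be the fundamental group of the star of groups with black
center $G$, edge groups $Z_i$, and white vertex groups $Y_i$. This
decomposition is separated, and $c(P)=c(G)$. The composition
\[
  P\onto H\onto G'
\]
is injective on vertex groups. By Lemma~\ref{lem:euler},
$c(G')\leq c(G)$. If equality holds then the composition is an
isomorphism, and hence so are both maps.

Now let $(\G,\HH)$ be a staircase. If $\G(0)$ is abelian then so are
all the groups, $c(\G(i))$ is constant, and $\ninj=0$. Otherwise every
$\G(i)$ is nonabelian. By Lemmas~\ref{lem:hierarchy}(1)
and~\ref{lem:cocycle},
\[
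  \betti(\G(0))-1\geq c(\G(0))\geq c(\G(1))\geq\dotsb\geq1,
\]
and the complexity drops at each index counted by $\ninj$. This proves
the bound.

\subsection{Extremal staircases}

In the free group on $x$ and $y$, put
\[
  G_k=\langle\, x^{2^k},\ y,\ x^{2^l}yx^{-2^l}\ (0\leq l<k)\,\rangle.
\]
The core graph of $G_k$ is a circle of $2^k$ edges labeled $x$, with
loops labeled $y$ at $k+1$ distinct vertices. So the $k+2$ listed
generators are a basis. For $k\geq1$ let $H_{k-1}$ be the free group of
rank $k+2$ obtained from $G_k$ by adjoining a formal square root of the
basis element $x^{2^k}$. Sending this root to $x^{2^{k-1}}$ extends the
inclusion $G_k<G_{k-1}$ to an epimorphism $H_{k-1}\onto G_{k-1}$. It is
not injective, since it lowers the rank. The flights
$(G_k,H_{k-1},G_{k-1})$, for $k=b-2,\dotsc,1$, form a staircase with
$\betti(\G(0))=b$ and $\ninj=b-2$. \qed

\section{Proof of Theorem~\ref{thm:krull}}

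The complexity can increase under an epimorphism of limit groups, so we
cannot induct on it directly. We induct instead on the largest
complexity of a group which can be inserted between the ends of the
sequence. We cut the sequence into boundedly many intervals, on each of
which the groups are nondegenerate quotients of a single group with a
hierarchy. After one more subdivision, Lemma~\ref{lem:main} shows that
the largest complexity drops on each piece. Inserting groups with
controlled splittings is also the strategy of \cite{L}. The difference
is that ours are not required to be limit groups.

\subsection{Lowering the Betti number}

The vertex group of an HNN extension can have the same Betti number as
the whole group. We show that this need not happen too many times in a
row. The use of a resolution to bound the depth of a hierarchy follows
\cite{L1}.

\begin{lemma}
  \label{lem:string}
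  Let $L$ be a nonabelian limit group and $b=\betti(L)$. There are
  finitely generated subgroups $L=P_0>P_1>\dotsb>P_m$, with
  $m\leq b\binom b2$, and for each $i\leq m$ a one-edged splitting of
  $P_i$ over a trivial or infinite cyclic group $C_i$, such that
  \begin{itemize}
  \item for $i<m$ the splitting is
    $P_i=\langle P_{i+1},t\mid tut^{-1}=v\rangle$, where $u\neq v$ in
    $H_1(P_{i+1};\Q)$, so that $\betti(P_{i+1})=b$;
  \item the vertex groups of $P_m$ have first Betti number less than
    $b$.
  \end{itemize}
\end{lemma}

\begin{proof}
  Embed $L$ in $\Gamma_r$ as in~\eqref{eq:ice}. Let
  $\rho_j\colon\Gamma_r\to\Gamma_j$ be the retraction which kills
  $\zee^{k_l}$ for $l>j$, and put $L^j=\rho_j(L)$. Call $j\geq1$
  \term{active} if $L^j$ is nonabelian and $L^j\onto L^{j-1}$ is not
  injective.

  At an active index the pair $(\betti,c)$ drops lexicographically. To
  see this, suppose $\betti(L^j)=\betti(L^{j-1})$. Then the kernel of
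  $L^j\onto L^{j-1}$ dies under the projection $\Gamma_j\to\zee^{k_j}$,
  as well as under $\Gamma_j\to\Gamma_{j-1}$. It therefore meets every
  vertex stabilizer of the tree of $\Gamma_j$ trivially, and
  Lemma~\ref{lem:euler} gives $c(L^{j-1})<c(L^j)$. Since
  $1\leq c(L^j)<\betti(L^j)\leq b$ whenever $L^j$ is nonabelian, at
  most $\binom b2$ indices are active.

  We build the $P_i$ while $j$ descends from $r$. Suppose that the last
  group $P$ constructed is nonabelian, has $\betti(P)=b$, and embeds
  under $\rho_j$. If $j=0$ then $P$ is free; split off a generator and
  stop. If $j\geq1$ is not active, then $P$ embeds under $\rho_{j-1}$.
  If $j$ is active, let $P$ act on the tree of $\Gamma_j$. If it fixes
  a vertex then the vertex is black, and again $P$ embeds under
  $\rho_{j-1}$. Otherwise let $\Delta$ be the quotient graph of the
  minimal subtree, and split $P$ along one edge of $\Delta$, with edge
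  group $C$.

  Suppose the edge separates. Then $P=A*_CB$ with $A\neq C\neq B$. If
  $C$ is trivial, $A$ and $B$ have Betti number less than $b$. If not,
  note that $Z_j$ is a direct factor of its centralizer, so $C$ is
  closed under taking roots in $P$. Hence $A$ and $B$ are noncyclic and
  have Betti number at least two. As $\betti(A)+\betti(B)\leq b+1$,
  both are again less than $b$. In either case we stop.

  Suppose the edge does not separate, so that $P=A*_C$. If
  $\betti(A)<b$ we stop. Otherwise the splitting is as in the first
  bullet. The group $A$ is nonabelian, as it contains two distinct
  elements which are conjugate in $P$. Add $A$ to the sequence and
  continue with the same $j$. Either $A$ fixes a vertex or its graph
  has smaller Betti number than $\Delta$. Since $\betti(\Delta)\leq b$,
  at most $b$ groups are added for each active index.
\end{proof}

\subsection{Covering a sequence by hierarchies}

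Put $g(b)=2(b!)^3$.

\begin{lemma}
  \label{lem:cover}
  Let $b\geq1$, and let $L_0\onto\dotsb\onto L_N$ be epimorphisms of
  limit groups, not necessarily proper, with $\betti(L_0)\leq b$. The
  indices can be divided into at most $g(b)$ intervals such that, for
  each interval $[p,q]$, the map $L_0\onto L_p$ factors as
  \[
    L_0\onto M\onto L_p,
  \]
  where $M$ has a hierarchy of size less than $g(b)$ for which
  $M\onto L_q$ is nondegenerate.
\end{lemma}

\begin{proof}
  If $L_0$ is abelian, use the at most $b+1$ intervals on which the
  rank is constant, and take $M=L_p$. This covers the case $b=1$. So
  suppose $L_0$ is nonabelian with $\betti(L_0)=b\geq2$, and that the
  lemma holds for $b-1$.

  Apply Lemma~\ref{lem:string} to $L_0$, and note that
  $2(m+2)\leq b^3$. Divide the indices into at most $m+2$ intervals, on
  each of which every $C_i$ either has trivial image throughout or has
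  infinite image throughout. Fix one of these, $I$. Let $i$ be least
  such that $C_i$ has trivial image on $I$, and let $i=m$ if there is
  no such index.

  For $j\in I$, the images in $L_j$ of the vertex groups of $P_i$ have
  Betti number less than $b$. This is clear if $i=m$. If $i<m$ it holds
  because $u$ and $v$ both die, and they are not both zero in
  $H_1(P_{i+1};\Q)$. Apply the inductive hypothesis to the sequence of
  images of each vertex group, and take the common refinement of the
  one or two resulting subdivisions of $I$. This has at most $2g(b-1)$
  intervals. On each of them, say $[p,q]$, each vertex group $A$ of
  $P_i$ has a quotient $\tilde A$ through which $A\to L_p$ factors, and
  $\tilde A$ has a hierarchy which is nondegenerate in $L_q$.

  If $C_i$ has trivial image on $I$ then it dies in each $\tilde A$,
  because $\tilde A$ is a quotient of the image of $A$ at the first
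  index of $I$. Otherwise $C_i$ embeds in each $\tilde A$. In both
  cases we may replace the vertex groups $A$ of $P_i$ by the groups
  $\tilde A$, and $C_i$ by its image. This gives a one-edged splitting
  of a quotient $\tilde P_i$ of $P_i$ through which $P_i\to L_p$
  factors.

  For $l=i-1,\dotsc,0$ in turn, both copies of $C_l$ embed in
  $\tilde P_{l+1}$, since they embed in $L_q$. Let $\tilde P_l$ be the
  corresponding HNN extension of $\tilde P_{l+1}$. It is a quotient of
  $P_l$ through which $P_l\to L_p$ factors. Then $M=\tilde P_0$ has a
  hierarchy which is nondegenerate in $L_q$, of size less than
  \[
    2(m+1)+2g(b-1)\leq b^3+2g(b-1)\leq g(b).
  \]
  The number of intervals is at most $2(m+2)g(b-1)\leq g(b)$.
\end{proof}

\subsection{Proper quotients lose complexity}

An epimorphism can lower the rank of an abelian subgroup without
changing $c$. We keep track of this with a vector space. For a group
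$L$, let $\V(L)$ be the rational vector space with generators $[x]$,
$x\in L$, and relations
\[
  [yxy^{-1}]=[x]\ \text{ for all }x,y,\qquad
  [xy]=[x]+[y]\ \text{ for commuting }x,y.
\]
Homomorphisms of groups induce linear maps. If $L$ is a limit group
then, by CSA, $\V(L)=\bigoplus Z\otimes\Q$, the sum being over
conjugacy classes of maximal abelian subgroups. In particular
$[x]\neq0$ whenever $x\neq1$.

\begin{lemma}
  \label{lem:drop}
  Let $M\onto L_p\onto\dotsb\onto L_q$ be epimorphisms, where the $L_i$
  are nontrivial limit groups. Suppose $M$ has a hierarchy of size $s$
  for which $M\onto L_q$ is nondegenerate. Then $[p,q]$ can be divided
  into at most $s+1$ intervals $[j,k]$ with the following property.

  Suppose $L_j\onto L_k$ factors as $L_j\onto Q\onto L_k$, where $Q$ is
  locally indicable and has a hierarchy. If $L_j\onto Q$ is not
  injective then $c(Q)<c(M)$.
\end{lemma}

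\begin{proof}
  Form a set $S\subset M$ as follows. Include a basis of each leaf and
  a generator of each nontrivial edge group. Next consider each node of
  the form $\langle A,t\mid tut^{-1}=v\rangle$ with $u\neq1$. If $u$
  and $v$ become conjugate in the image of $A$ in some $L_i$, take the
  least such $i$, choose $a\in A$ with $v=aua^{-1}$ in $L_i$, and
  include $a^{-1}t$. Then $|S|\leq s$. The dimension of the span of $S$
  in $\V(L_i)$ is nonincreasing in $i$. Divide $[p,q]$ into the at most
  $s+1$ intervals on which it is constant, and fix one of them,
  $[j,k]$.

  Call $x\in L_j$ \term{protected} if $[x]$ lies in the span of $S$,
  and call a subgroup protected if all its elements are. The span of
  $S$ injects into $\V(L_k)$, so protected subgroups embed in $L_k$,
  and hence in $Q$. Being protected is invariant under conjugation. An
  abelian group generated by protected elements is protected, and so is
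  a cyclic group containing a nontrivial protected element.

  Suppose $c(Q)\geq c(M)$, and put $D=\D(Q)$. The map $M\onto Q$ is
  nondegenerate. By Lemma~\ref{lem:hierarchy}(2), the surjection
  $H_1(M;D)\onto H_1(Q;D)$ is an isomorphism, and
  \begin{equation}
    \label{eq:inj}
    H_1(P;D)\to H_1(Q;D)\quad\text{is injective for every node $P$ of $M$.}
  \end{equation}
  Write $\bar P$ for the image of a node $P$ in $L_j$. We show, working
  up from the leaves, that
  \begin{itemize}
  \item[($*$)] $\bar P$ embeds in $Q$, and its noncyclic abelian
    subgroups are protected.
  \end{itemize}
  For $P=M$ this says that $L_j\onto Q$ is injective, which proves the
  lemma.

  If $P$ is a leaf then $\bar P$ is protected, and ($*$) holds. Let
  $P=A*_CB$ or $A*_C$, and assume ($*$) for its children. We factor
  $P\onto\bar P$ as $P\onto\hat P\onto\bar P$, where $\hat P$ has a
  separated decomposition. Its black vertex groups are the images of
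  the children, and it has one white vertex group $Y<L_j$. This is a
  version of the usual pulling of centralizers; compare
  \cite[Appendix~A]{L4}. Elements of $P$ and their images are given the
  same names.
  \begin{itemize}
  \item If $C$ is trivial, let $\hat P$ be $\bar A*\bar B$ or
    $\bar A*\zee$, with $Y$ trivial.
  \item If $P=A*_{\langle u\rangle}B$, put $Z=Z_{\bar A}(u)$,
    $Z'=Z_{\bar B}(u)$ and $Y=\langle Z,Z'\rangle$. Let
    $\hat P=\bar A*_ZY*_{Z'}\bar B$.
  \item If $P=\langle A,t\mid tut^{-1}=v\rangle$, and $u$ and $v$ are
    not conjugate in $\bar A$, put $Z=Z_{\bar A}(u)$,
    $Z'=Z_{\bar A}(v)$ and $Y=\langle Z,t^{-1}Z't\rangle$. Join
    $\bar A$ to $Y$ by two edges, with groups $Z$ and $Z'$, the second
    having stable letter $t$. The groups $Z$ and $Z'$ are not conjugate
    in $\bar A$. For otherwise an $\bar A$--conjugate of $v$ would
    commute with $u$, and would equal $u$ by CSA in $L_j$.
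  \item If instead $u$ and $v$ are conjugate in $\bar A$, then the
    element $a^{-1}t\in S$ commutes with $u$ in $L_j$. Put
    $Z=Z_{\bar A}(u)$ and $Y=\langle Z,a^{-1}t\rangle$. Let
    $\hat P=\bar A*_ZY$, and send $t$ to the product of $a\in\bar A$
    and $a^{-1}t\in Y$.
  \end{itemize}
  In the last three cases $Y$ centralizes $u\neq1$ in $L_j$, so it is
  abelian. Each of $Z$ and $Z'$ is protected: by ($*$) if it is
  noncyclic, and because it contains a conjugate of $u$ if it is
  cyclic. Thus $Y$ is protected, and all vertex groups of $\hat P$
  embed in $Q$.

  Since $H_1(P;D)\to H_1(\hat P;D)$ is onto, \eqref{eq:inj} shows that
  $H_1(\hat P;D)\to H_1(Q;D)$ is injective. By Lemma~\ref{lem:main},
  $\hat P$ embeds in $Q$. Therefore $\hat P\cong\bar P$, and $\bar P$
  embeds in $Q$. A noncyclic abelian subgroup of $\bar P$ is conjugate
  into a vertex group of $\hat P$, and so is protected. This proves
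  ($*$).
\end{proof}

\subsection{The upper bound}

Consider sequences of proper epimorphisms of nontrivial limit groups
with Betti numbers at most $n$. The \term{height} of such a sequence
$L_0\onto\dotsb\onto L_N$ is the largest value of $c(Q)$ over
factorizations
\[
  L_0\onto Q\onto L_N
\]
of the composition in which $Q$ is locally indicable and has a
hierarchy. One may take $Q=L_0$, so by Lemma~\ref{lem:hierarchy} the
height lies between $0$ and $n-1$. Let $T(d)$ be the supremum of the
number of groups in a sequence of height at most $d$, so that
$T(-1)=0$.

Take a sequence of height at most $d$. Subdivide it by
Lemma~\ref{lem:cover}, and subdivide each piece by
Lemma~\ref{lem:drop}. This gives at most $R=g(n)^2$ intervals. Let
$[j,k]$ be one of them, and let $M$ be the associated group. By
Lemma~\ref{lem:hierarchy}(4) $M$ is locally indicable, so $c(M)\leq d$.
If $k>j$, any group $Q$ which competes for the height of
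$L_{j+1}\onto\dotsb\onto L_k$ is a proper quotient of $L_j$. By
Lemma~\ref{lem:drop}, this height is less than $d$. Hence
\[
  T(d)\leq R\,(1+T(d-1)),
\]
and so
\[
  T(n-1)\leq(R+1)^n=\bigl(4(n!)^6+1\bigr)^n\leq n^{6n^2}.
\]
In Theorem~\ref{thm:krull} the $k$ groups $L_0,\dotsc,L_{k-1}$ are
nontrivial, so $k\leq T(n-1)$.

\subsection{Long sequences}

We construct, by induction on $n\geq2$, a sequence of proper
epimorphisms of limit groups
\[
  \free_n=A_0\onto\dotsb\onto A_{k-2}=\zee^2\onto\zee\onto1,
  \qquad k=3\cdot2^{n-2},
\]
such that, for $i<k-2$, the group $A_i$ is nonabelian and the kernel of
$A_i\onto A_{i+1}$ contains an element $w_i\neq1$ which generates its
own centralizer. For $n=2$ take $\free_2\onto\zee^2\onto\zee\onto1$,
with $w_0$ the commutator of a basis.

Given the sequence for $n$, put $B_i=\langle A_i,t\mid[t,w_i]=1\rangle$
for $i<k-2$. This is an extension of a centralizer, and so is a limit
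group. There are epimorphisms
\[
  A_i*\langle t\rangle\onto B_i\onto A_{i+1}*\langle t\rangle,
\]
which are proper because the first kills $[t,w_i]$ and the second kills
$w_i$. Concatenate them, and finish with
\[
  \zee^2*\zee\onto\free_2\onto\zee^2\onto\zee\onto1.
\]
The result starts at $\free_{n+1}$ and has length $2(k-2)+4=2k$.

It remains to check the condition on kernels. Each group before the
final $\zee^2$ is nonabelian, and has a separated decomposition with a
hyperbolic element $h$. Let $x\neq1$ lie in the kernel of the next map.
If $x$ is elliptic then its fixed set is bounded, so for large $l$ it
is disjoint from that of $h^lxh^{-l}$, and $xh^lxh^{-l}$ is hyperbolic.
Thus the kernel contains a hyperbolic element. The centralizer of this
element is cyclic, and lies in the kernel because the quotient is
torsion free. This completes the proof of Theorem~\ref{thm:krull}. \qed

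\section{Cycles and cocycles}
\label{sec:cycles}

We now prove the two postponed lemmas. The first is reduced to the fact
that noncommuting elements of a free group have different endpoints.

\begin{proof}[Proof of Lemma~\ref{lem:cocycle}]
  Let $I$ be the augmentation ideal of $\Q A$, and let $J$ be its
  quotient by the left ideal generated by $x-1$ and $y-1$. Both are
  finitely presented. Fix a hierarchy for $A$. If $\Q A\to D$ is a map
  to a division ring which is nontrivial and nondegenerate on $A$, the
  exact sequence
  \[
    0\to H_1(A;D)\to D\otimes I\to D\to0
  \]
  and Lemma~\ref{lem:hierarchy}(2) give $\dim D\otimes I=c(A)+1$.

  Choose a nondegenerate homomorphism from $A$ to a free group $F$ of
  finite rank $r$, such that the images $\bar x$ and $\bar y$ of $x$
  and $y$ do not commute. Fix a bi-invariant order on $F$. Let $E$ be
  the Malcev--Neumann division ring of formal sums
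  $\sum_{f\in F}\lambda_ff$, $\lambda_f\in\Q$, with well ordered
  support. We claim that $x-1$ and $y-1$ are linearly independent in
  $E\otimes I$.

  It suffices to check this for their images in
  $E\otimes_{\Q F}I_F=E^r$, where $I_F$ is the augmentation ideal of
  $\Q F$. Regard elements of $E^r$ as possibly infinite $1$--chains on
  the Cayley tree of $F$. Then $w-1$ corresponds to the vector
  $\partial w$ of Fox derivatives, which is the segment from $1$ to
  $w$. Suppose $\alpha\,\partial\bar x=\beta\,\partial\bar y$, with
  $\alpha$ and $\beta$ not both zero. Applying $E\otimes I_F\to E$
  gives $\alpha(1-\bar x)=\beta(1-\bar y)\neq0$, and therefore
  \[
    (1-\bar x)^{-1}\partial\bar x=(1-\bar y)^{-1}\partial\bar y.
  \]
  The expression $(1-w)^{-1}\partial w$ is unchanged when $w$ is
  inverted, so we may assume $\bar x,\bar y>1$. For $w>1$ it equals
  $\sum_{l\geq0}w^l\partial w$, which is the ray from $1$ to the
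  attracting endpoint of $w$. Thus $\bar x$ and $\bar y$ fix a common
  end of the tree, and so commute. This contradiction proves the claim.

  It follows that $\dim E\otimes J=c(A)-1$, and in particular
  $c(A)\geq1$. By (D3), $\dim\D(A)\otimes J\leq c(A)-1$. As
  $\D(A)\otimes I$ has dimension $c(A)+1$, the elements $x-1$ and $y-1$
  are independent in it. Choose a linear functional $\lambda$ on
  $\D(A)\otimes I$ taking them to $0$ and $1$, and put
  $\delta(a)=\lambda(1\otimes(a-1))$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
  Put $D=\D(Q)$, $K=\ker\pi$ and $N=\pi(P)$. There is an exact sequence
  \[
    H_2(N;D)\to D\otimes_{\zee N}K^{\mathrm{ab}}\to H_1(P;D)\to H_1(N;D).
  \]
  The first term vanishes by Lemma~\ref{lem:hierarchy}(3), and the last
  map is injective by hypothesis. So
  $D\otimes_{\zee N}K^{\mathrm{ab}}=0$, and every $N$--equivariant
  homomorphism $K^{\mathrm{ab}}\to D$ is zero. Assuming $K\neq1$, we
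  construct one which is not.

  The group $K$ acts freely on the Bass--Serre tree $T$ of $P$. Thus
  $X=K\backslash T$ is a bipartite graph on which $N$ acts, and
  $H_1(X;\zee)\cong K^{\mathrm{ab}}$ as $N$--modules. Orient all edges
  from black to white. Since $K\neq1$, the graph $X$ contains an
  embedded circle $\gamma$. Let $v$ be a black vertex of $\gamma$, let
  $e_1$ and $e_2$ be the edges of $\gamma$ at $v$, and let $A<N$ be the
  stabilizer of $v$. The action of $A$ on the set $\lk(v)$ of edges at
  $v$ is isomorphic to the corresponding action at a lift of $v$ to
  $T$. In particular $A$ is a limit group.

  We first find a cocycle $\delta\colon A\to\D(A)$ and a map
  $f\colon\lk(v)\to\D(A)$ such that
  \begin{equation}
    \label{eq:affine}
    f(ae)=af(e)+\delta(a)\ \text{ for all }a\in A,\ e\in\lk(v),
    \qquad f(e_1)\neq f(e_2).
  \end{equation}
  If one of the two edges, say $e_1$, has trivial stabilizer, take
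  $\delta=0$, put $f(ae_1)=a$, and let $f$ vanish on the other orbits.

  Otherwise choose nontrivial $x,y\in A$ fixing $e_1$ and $e_2$
  respectively. They do not commute, since the decomposition is
  separated. Take $\delta$ from Lemma~\ref{lem:cocycle}, and let $A$
  act on $\D(A)$ by $a\cdot d=ad+\delta(a)$. Each $a\neq1$ has exactly
  one fixed point, namely $(1-a)^{-1}\delta(a)$, and hence so does each
  nontrivial abelian subgroup. If $e$ has nontrivial stabilizer, let
  $f(e)$ be the fixed point of that stabilizer. On free orbits, let $f$
  be any equivariant map. Then $f(e_1)=0$ and $f(e_2)=(1-y)^{-1}$, so
  \eqref{eq:affine} holds.

  For a $1$--cycle $\sigma$ of $X$, write $\sigma(e)$ for the
  coefficient of the edge $e$, and define
  \[
    \Phi(\sigma)=\sum_{hA\in N/A}\ h\sum_{e\in\lk(v)}\sigma(he)f(e)\ \in D.
  \]
  The sum is finite. Because $\sigma$ is a cycle,
  $\sum_{e\in\lk(v)}\sigma(he)=0$ for every $h$. Hence, for $a\in A$,
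  \[
    ha\sum_e\sigma(hae)f(e)
    =h\sum_e\sigma(hae)\bigl(f(ae)-\delta(a)\bigr)
    =h\sum_e\sigma(he)f(e).
  \]
  So $\Phi$ does not depend on the choice of coset representatives, and
  it is therefore an $N$--equivariant homomorphism $H_1(X;\zee)\to D$.

  The term of $\Phi(\gamma)$ indexed by $hA$ lies in $h\D(A)$, and the
  term indexed by $A$ is $\pm(f(e_1)-f(e_2))\neq0$. By (D2),
  $\Phi(\gamma)\neq0$. This contradiction shows that $K=1$.
\end{proof}

\end{document}
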